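# The lens space summand of a reducible surgery, and reducible Legendrian surgeries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a reducible surgery on any nontrivial knot in $S^3$ has the lens space summand predicted by the cabling conjecture. We deduce that the trace of every reducible Legendrian surgery is the boundary sum of a disk bundle over $S^2$ and a contractible manifold. Lidman and Sivek proved that knots with $\overline{tb}\ge 0$ have no reducible Legendrian surgery. We extend this to every knot $K$ for which $\nu^+(K)$, $\nu^+(\overline K)$ or the Arf invariant is nonzero. We also show that the companion of a Legendrian large cable is Lagrangian slice, and we prove the cabling conjecture for positive knots of genus $g$ whenever $2g-1$ is a prime power.

## 1. Introduction

Write $O$ for the unknot and $\overline K$ for the mirror of $K$. Let $X_n(K)$ be the trace of $n$-surgery, so $D_n=X_n(O)$ is the disk bundle over $S^2$ with Euler number $n$. Set $L(p,q)=S^3_{-p/q}(O)$. All diffeomorphisms preserve orientation.

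The cable $C_{a,r}(J)$ has winding number $a\geq 2$, and torus knots count as cables. We have
$$S^3_{ar}(C_{a,r}(J))\cong S^3_{a/r}(O)\,\#\,S^3_{r/a}(J).$$
The cabling conjecture asserts that these are the only reducible surgeries on nontrivial knots.

### 1.1 Previous results

**Reducible surgeries.** A reducing slope of a nontrivial knot is a nonzero integer [Ga, GL1], and the surgered manifold has a lens space summand [GL2]. The cabling conjecture holds in the following cases, among others:

- non-hyperbolic knots [Mo, Sc];
- surgeries that are connected sums of lens spaces [Gr];
- knots of bridge number at most five [Gv];
- Floer-thin knots [D, BD].

For hyperbolic knots, Zufelt's work [Z] bounds the order of the lens space summand by half the bridge number. To my knowledge, the lens space itself had not been identified in general.

**Legendrian surgeries.** The integers $n<\overline{tb}(K)$ are the slopes of Legendrian surgeries on $K$. The main theorem of Lidman and Sivek [LS, Theorem 1.6] says that none of these is reducible if $\overline{tb}(K)\ge0$.

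For $\overline{tb}(K)<0$, they showed that a reducible Legendrian surgery has trace $D_n\natural Z$ with $Z$ contractible, except possibly when
$$(\overline{tb}(K),n)=(-6,-7)\qquad\text{or}\qquad 4\lfloor \overline{tb}(K)/2\rfloor+6\le n<\overline{tb}(K) \tag{1}$$
[LS, Theorem 1.11]. The later classification of fillings of lens spaces does not remove (1). Indeed, infinitely many lens spaces other than $L(p,1)$ are Legendrian surgeries on knots [ER].

Yasui [Y] showed that reducible Legendrian surgeries exist. His examples are *Legendrian large* cables, meaning that $\overline{tb}(C_{p,q}(J))>pq$. Such a cable must have $q=-1$ [LS, Corollary 1.17]. Chakraborty, Etnyre and Min asked whether $J$ must be Lagrangian slice [CEM, Question 2]; see also [ELT, §1].

**Positive knots.** A non-cabled positive knot of genus $g$ can only have the reducing slope $2g-1$, and the cabling conjecture holds for positive knots of genus 2 [LS, Theorems 1.7 and 1.8].

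### 1.2 New results

The first theorem has no contact-geometric hypothesis.

**Theorem A.** *Let $K\subset S^3$ be a nontrivial knot with $S^3_n(K)$ reducible. Then $n=ar$ for coprime integers $a\ge2$ and $r$, and*
$$S^3_n(K)\cong S^3_{a/r}(O)\,\#\,Y,\qquad |H_1(Y)|=|r|.$$

The second removes all the exceptions in (1). Here $\sigma_K$ is the Tristram–Levine signature and $\nu^+$ is the concordance invariant of Hom and Wu [HW].

**Theorem B.** *Let $K$ be a nontrivial knot with $S^3_n(K)$ reducible. Suppose that $n<\overline{tb}(K)$, or more generally that $X_n(K)$ admits a Stein structure. Then $n=-p$ with $p\ge 2$, and:*

1. *$X_n(K)\cong D_{-p}\,\natural\, Z$ with $Z$ a contractible Stein domain. In particular, $S^3_n(K)\cong L(p,1)\#\partial Z$.*
2. *$\nu^+(K)=\nu^+(\overline K)=0$.*
3. *$\operatorname{Arf}(K)=0$, and $\sigma_K(\zeta)=0$ whenever $\zeta^p=1$.*

Yasui's examples realize every $p\geq 2$. So the lens space summands of reducible Legendrian surgeries are exactly the $L(p,1)$.

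**Corollary.** *If one of $\nu^+(K)$, $\nu^+(\overline K)$, $\operatorname{Arf}(K)$ is nonzero, then every surgery on $K$ with coefficient less than $\overline{tb}(K)$ is irreducible. In particular, this holds whenever $\tau(K)\ne0$.*

The last sentence follows from $\tau\le\nu^+$ [HW], applied to $K$ and $\overline K$. Since $\overline{tb}(K)\le2\tau(K)-1$ [Pl], the hypothesis $\overline{tb}(K)\geq0$ forces $\tau(K)>0$. Thus the corollary contains the main theorem of [LS], and it needs no assumption on $\overline{tb}(K)$.

The third theorem answers the question of [CEM].

**Theorem C.** *If $p\geq2$ and $\overline{tb}(C_{p,q}(J))>pq$, then $q=-1$ and some Legendrian representative of $J$ bounds a Lagrangian disk in the standard $B^4$. Consequently, a non-hyperbolic knot with a reducible Legendrian surgery is the $(p,-1)$-cable of a Lagrangian slice knot, and is smoothly slice.*

**Theorem D.** *A nontrivial positive knot has no reducing slope whose absolute value is a prime power. Hence the cabling conjecture holds for positive knots of genus $g$ whenever $2g-1$ is a prime power, and it holds for all positive knots of genus at most $7$.*

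We do not prove the cabling conjecture, even for Legendrian surgeries.

The proof of Theorem A uses the great webs of Gordon and Luecke. It also uses an edge count due to Zufelt [Z, Proposition 3.1], who applied it to prove a divisibility property of webs. The new observation is that this count determines the homology class of the dual knot in the lens space summand. The linking form then determines the lens space.

## 2. The lens space summand

Let $K$ be nontrivial and let $M=S^3_n(K)$ be reducible. Write $M=E\cup V$, where $E$ is the knot exterior and $V$ is the surgery solid torus. Let $K^*$ be the core of $V$.

Since $n$ is a nonzero integer, $M$ is a rational homology sphere. We orient $K^*$ so that it is homologous to a meridian of $K$.

### 2.1 Intersection graphs

In this subsection $K$ is hyperbolic. We recall the standard setup; see [Go] or [Z, §2].

Choose an essential sphere $S\subset M$ meeting $V$ in the least possible number $m$ of meridian disks. Number these disks $u_1,\dots,u_m$ in order along $K^*$. The planar surface $P=S\cap E$ is essential. Since $S$ separates, $m$ is even, and $K^*$ crosses $S$ in one direction at the odd disks and in the other direction at the even disks. Since $E$ contains no essential sphere or annulus, $m\geq4$.

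By thin position [Ga, GL2], there is a sphere $\widehat Q\subset S^3$ meeting $K$ transversely such that $Q=\widehat Q\cap E$ has the following properties.

- No arc of $P\cap Q$ is boundary-parallel in $P$ or in $Q$.
- No circle of $P\cap Q$ bounds a disk in $Q$.
- Each component of $\partial Q$ meets each $\partial u_i$ exactly once.

The arcs of $P\cap Q$ are the edges of a graph $G_Q\subset\widehat Q$, whose vertices are the disks of $\widehat Q\setminus Q$. Each vertex has the sign of the corresponding intersection of $K$ with $\widehat Q$. An edge end has *label* $i$ if it lies on $\partial u_i$. Thus each label occurs exactly once at each vertex. The *parity rule* says that an edge joining vertices of the same sign has one odd label and one even label.

An *$x$-cycle* is a cycle whose vertices have the same sign, and which can be oriented so that the tail of each edge has label $x$. It is *great* if it bounds a disk in $\widehat Q$ in which all vertices have the same sign. It is a *Scharlemann cycle* if it bounds a disk face of $G_Q$. All edges of a Scharlemann cycle carry the same pair of consecutive labels. Its length is at least 2, because there are no boundary-parallel arcs.

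We use three known theorems, which are collected for this setting in [Z, §§2.2–2.3].

**(G1)** (Gordon–Luecke [GL2]; see [Go, §6] and [Z, Theorem 2.3].) The graph $G_Q$ contains a *great web*. This is a nonempty connected subgraph $\Lambda$ such that:

- all vertices of $\Lambda$ have the same sign;
- $\Lambda$ lies in a disk containing no other vertices of $G_Q$;
- at most $m-2$ edge ends at vertices of $\Lambda$ belong to edges outside $\Lambda$.

These exceptional edge ends are called *ghosts*.

**(G2)** (Hoffman [Hf].) Every great $x$-cycle in $G_Q$ is a Scharlemann cycle.

**(G3)** (Gordon–Luecke [GL3].) All Scharlemann cycles in $G_Q$ have the same pair of labels.

The following consequence is attributed to Gordon and Luecke in [Z, Lemma 2.4].

**Lemma 2.1.** *After a cyclic renumbering of the $u_i$, the web $\Lambda$ contains a Scharlemann cycle with labels $\{1,2\}$. It has no ghost labelled $1$ or $2$, and exactly one ghost with each other label.*

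*Proof.* Suppose that no ghost has label $x$. Walk in $\Lambda$, always leaving a vertex by its edge end labelled $x$. By the parity rule the walk never backtracks, so it produces an $x$-cycle in $\Lambda$. This cycle is great, so by (G2) it is a Scharlemann cycle with $x$ as one of its labels.

By (G3), at most two labels can therefore be free of ghosts. There are $m$ labels and at most $m-2$ ghosts. So exactly two labels are free of ghosts, they are the labels of a Scharlemann cycle in $\Lambda$, and each other label has exactly one ghost. ∎

Fix such a Scharlemann cycle. Let $a\ge2$ be its length and let $F$ be the face it bounds. Viewed on $S$, its edges are $a$ disjoint arcs from $u_1$ to $u_2$. The complement in $S$ of $u_1$, $u_2$ and these arcs consists of $a$ open disks, which we call *regions*.

**Lemma 2.2.** *Each region contains equally many odd and even disks $u_i$.*

*Proof.* Let $v\geq a$ be the number of vertices of $\Lambda$, and view the edges of $\Lambda$ as disjoint arcs on $S$. Each arc joins an odd disk to an even disk. By Lemma 2.1, exactly $v$ arcs end on each of $u_1$ and $u_2$, and exactly $v-1$ end on each other $u_i$.

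Let $R$ be a region containing $m_o$ odd disks and $m_e$ even disks. For $i=1,2$, let $k_i$ be the number of arcs that have interior in $R$ and end on $u_i$. Counting the arcs in $R$ by their odd ends and by their even ends gives
$$(v-1)m_o+k_1=(v-1)m_e+k_2 .$$
The Scharlemann cycle accounts for $a$ of the arcs at each of $u_1$ and $u_2$. Hence $0\le k_i\le v-a\le v-2$, and so $|k_1-k_2|<v-1$. It follows that $m_o=m_e$. ∎

### 2.2 The class of the dual knot

We return to an arbitrary nontrivial knot $K$.

**Proposition 2.3.** *There is a decomposition $M=L\#Y$, with $L$ a lens space of order $a\geq2$, such that the component of $[K^*]$ in $H_1(L)$ is the class of the core of a Heegaard solid torus of $L$. If $K=C_{a,r}(J)$ and $n=ar$, then $L$ can be taken to have order equal to the winding number $a$.*

*Proof.* First suppose that $K$ is hyperbolic, and keep the notation of §2.1. Let $H\subset V$ be the 1-handle between $u_1$ and $u_2$. Let $M_1$ be the closure of the component of $M\setminus S$ that contains the interior of $H$. Put $V_1=\overline{M_1\setminus H}$, so that $\partial V_1$ is a torus.

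The face $F$ is a properly embedded disk in $V_1$, disjoint from $K^*$. Its boundary runs $a$ times over $H$, always in the same direction, so it is essential in $\partial V_1$.

Compress $\partial V_1$ along $F$ and push the result into $V_1$. This gives a sphere meeting $V$ in $m-2$ meridian disks. By minimality of $m$, this sphere bounds a ball in $M$. The side containing the essential sphere $S$ is not a ball, so the other side is. Therefore $V_1$ is a solid torus with meridian disk $F$.

Cap off $M_1$ with a ball $B$, and put
$$L=M_1\cup B,\qquad V_0=B\cup H .$$
Then $L=V_0\cup V_1$ is a genus one Heegaard splitting, and its two meridians have intersection number $\pm a$. So $L$ is a lens space of order $a$, and $M=L\#Y$ for some $Y$.

Identify $H_1(L)\cong H_1(L,B)\cong H_1(M_1,S)$. The component of $[K^*]$ in this group is the sum of the classes of the oriented arcs of $K^*\cap M_1$. One of these arcs is the core of $H$, and it represents the core of $V_0$. We claim that the remaining arcs sum to zero.

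The remaining arcs lie in $V_1\setminus F$. Their initial points are the centers of $u_3,u_5,\dots,u_{m-1}$, and their terminal points are the centers of $u_4,u_6,\dots,u_m$. By Lemma 2.2, we can join terminal points to initial points in pairs, using paths that each stay in one region.

These paths lie in $S$, so adding them does not change the class in $H_1(M_1,S)$. They also miss $F$. The result is a 1-cycle in the solid torus $V_1$ that is disjoint from a meridian disk, so it is null-homologous. This proves the claim.

Now suppose that $K$ is not hyperbolic. By [Mo, Sc], we have $K=C_{a,r}(J)$ and $n=ar$. Place $K$ on the boundary of a tubular neighborhood $N$ of $J$. Let $S$ be the annulus $\partial N\cap E$, capped off by two meridian disks of $V$. One side of $S$ is $M_1=V_1\cup H$, where $V_1=N\cap E$ is a solid torus and $H$ is one half of $V$. The meridian of $H$ winds $a$ times around $V_1$. Define $L$ and $V_0$ as before. Then $K^*\cap M_1$ is just the core of $H$, so the conclusion holds. ∎

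### 2.3 Proof of Theorem A

Let $M=L\#Y$ and $L=V_0\cup V_1$ be as in Proposition 2.3. The group $H_1(M)=H_1(L)\oplus H_1(Y)$ is cyclic of order $|n|$. Hence $n=ar$, where $|r|=|H_1(Y)|$ is coprime to $a$.

Write $[K^*]=\kappa+y$, where $\kappa$ is the class of the core of $V_0$ and $y\in H_1(Y)$.

Identify $V_0$ with the exterior of $O$, preserving orientation. Then $L=S^3_{a/s}(O)$ for some $s$ coprime to $a$, and $\kappa$ is the class of a meridian of $O$. Twisting along a meridian disk of $V_0$ changes $s$ by $a$. So the pair $(L,\pm\kappa)$ is determined by $a$ and by $s$ modulo $a$.

Let $\ell$ denote the linking form. With the usual sign convention, the meridian in $b/c$-surgery on any knot has self-linking $-c/b\in\mathbb Q/\mathbb Z$. Therefore
$$\ell([K^*],[K^*])=-\frac1{ar},\qquad \ell(\kappa,\kappa)=-\frac sa .$$
The summands $H_1(L)$ and $H_1(Y)$ are orthogonal, and $ry=0$. It follows that
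$$-\frac1a=\ell(r[K^*],[K^*])=\ell(r\kappa,\kappa)=-\frac{rs}{a}\quad\text{in }\mathbb Q/\mathbb Z .$$
We have shown that
$$(L,\pm\kappa)\cong\big(S^3_{a/s}(O),\ \pm\text{meridian}\big),\qquad rs\equiv1\pmod a. \tag{2}$$
When $rs\equiv1\pmod a$, exchanging the Heegaard tori gives an orientation-preserving diffeomorphism $S^3_{a/s}(O)\cong S^3_{a/r}(O)$. This proves Theorem A. ∎

## 3. Signatures and positive knots

**Proposition 3.1.** *With $a$ and $r$ as in §2.3, we have $\sigma_K(\zeta)=\sigma_{T_{a,r}}(\zeta)$ whenever $\zeta^a=1$. In particular, if $|r|=1$, then $\sigma_K(\zeta)=0$ whenever $\zeta^n=1$.*

*Proof.* The case $\zeta=1$ is trivial. Let $\zeta=e^{2\pi ij/a}$ with $0<j<a$. Let $\chi$ be the character of $H_1(S^3_n(K))$ that sends the meridian to $\zeta$. The surgery formula for the Casson–Gordon signature invariant [CG, Lemma 3.1] is
$$\sigma(S^3_n(K),\chi)=\sigma_K(\zeta)-\operatorname{sgn}(n)+\frac{2nj(a-j)}{a^2}. \tag{3}$$
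This invariant is additive under connected sum, vanishes for the trivial character, and is unchanged when $\chi$ is replaced by $\bar\chi$.

Since $\gcd(a,r)=1$, the character $\chi$ is trivial on $H_1(Y)$. Hence $\chi(\kappa)=\zeta$, and the left side of (3) equals $\sigma(L,\chi|_{H_1(L)})$. By (2), this number depends only on $a$, $r$ and $\zeta$.

The same computation applies to $ar$-surgery on $T_{a,r}=C_{a,r}(O)$. If $|r|\ge2$, this follows from the cable case of Proposition 2.3. If $|r|=1$, then $T_{a,r}=O$, and the surgery together with its meridian is itself the pair (2). Comparing (3) for $K$ and for $T_{a,r}$ proves the proposition. ∎

**Proof of Theorem D.** Let $K$ be a nontrivial positive knot. It can be turned into the right-handed trefoil by changing positive crossings to negative ones. Consequently $\sigma_K(\zeta)<0$ whenever $|\zeta|=1$ and $\operatorname{Re}\zeta<1/2$ [Pr, PT].

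Suppose that $n$ is a reducing slope and that $N=|n|$ is a prime power. Since $a\geq2$ and $\gcd(a,r)=1$, we must have $|r|=1$. The root of unity $\zeta=e^{2\pi i\lfloor N/2\rfloor/N}$ has negative real part, so $\sigma_K(\zeta)<0$. This contradicts Proposition 3.1.

By [LS, Theorem 1.7], a counterexample to the cabling conjecture among positive knots of genus $g$ has slope $2g-1$. So there is none when $2g-1$ is a prime power. For $2\le g\le7$ these slopes are $3,5,7,9,11,13$, which are all prime powers. For $g=1$ the slope is $1$, which Theorem A excludes. ∎

## 4. Proof of Theorem B

If $n<\overline{tb}(K)$, then $X=X_n(K)$ is the trace of a Legendrian surgery, so it is Stein. From now on we assume only that $X$ is Stein.

### Part (1)

By Theorem A, $\partial X=L\#Y$, where $L=S^3_{a/r}(O)$ and $n=ar$. We first follow the argument of [LS, Proposition 1.4].

The tight contact structure on $\partial X$ splits as a contact connected sum [Co]. Eliashberg's theorem on Stein fillings of connected sums ([CE]; see [LS, Theorem 1.3]) then gives $X\cong W\natural Z$, where $W$ and $Z$ are Stein fillings of $L$ and $Y$.

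Both $W$ and $Z$ are simply connected, and $H_2(W)\oplus H_2(Z)\cong\mathbb Z$. Since $H_1(\partial W)\ne0$, we have $H_2(W)\neq0$. Therefore $W$ has intersection form $\langle n\rangle$, and $H_2(Z)=0$. A Stein domain has no handles of index greater than two, so $Z$ is contractible. Thus $Y$ is a homology sphere and $|r|=1$.

Stein fillings of lens spaces have $b_2^+=0$ [Li], so $n<0$. Hence $r=-1$. Setting $p=a$, we obtain
$$n=-p,\qquad L=S^3_{-p}(O)=L(p,1).$$

Every Stein filling of any contact structure on $L(p,1)$ is diffeomorphic to $D_{-p}$, or else $p=4$ and the filling is a rational homology ball [Mc, PV]. Since $b_2(W)=1$, we conclude that $W\cong D_{-p}$.

### Part (2)

Let $V_s(K)\geq0$ be the usual knot Floer invariants, as in [NW]. Recall that $\nu^+(K)=0$ if and only if $V_0(K)=0$ [HW].

*The mirror.* We have $S^3_p(\overline K)\cong S^3_p(O)\#(-Y)$, and $d(Y)=0$ because $Y$ bounds a contractible manifold. So $S^3_p(\overline K)$ and $S^3_p(O)$ have the same multiset of $d$-invariants. The formula of Ni and Wu [NW] is
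$$d(S^3_p(\overline K),i)=d(S^3_p(O),i)-2\max\{V_i(\overline K),V_{p-i}(\overline K)\},\qquad 0\le i<p .$$
Summing over $i$ shows that every maximum is zero. In particular, $V_0(\overline K)=0$.

*The knot itself.* We use the cobordism maps of the trace, in the spirit of [HMP]. Work over $\mathbb F_2[[U]]$. The integer surgery formula ([OS, Theorem 1.1]; see [MO] for the completed minus version and its cobordism maps) gives the following facts.

- The group $\mathbf{HF}^-(S^3_{-p}(K))$ is the homology of the mapping cone of a map $\mathcal D:\prod_sA_s\to\prod_sB_s$. Its components are $v_s:A_s\to B_s$ and $h_s:A_s\to B_{s-p}$.
- Each $H_*(B_s)$ is $\mathbb F_2[[U]]$, with a homogeneous generator $b_s$. On homology, the images of $v_s$ and $h_s$ are the ideals $(U^{V_s(K)})$ and $(U^{V_s(K)+s})$.
- The inclusion of $B_s$ into the cone induces the cobordism map of $X\setminus B^4$ in the $\mathrm{Spin}^c$ structure whose first Chern class evaluates to $2s+p$ on a fixed generator of $H_2(X)$.

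Let $\mathfrak t_\pm$ be the $\mathrm{Spin}^c$ structures with evaluations $\pm p$. Their cobordism maps $\Phi_+$ and $\Phi_-$ send the generator of $\mathbf{HF}^-(S^3)$ to the classes of $b_0$ and $b_{-p}$ respectively.

For the unknot, $v_0$ and $h_0$ are isomorphisms on homology. Hence $b_0+b_{-p}$ vanishes in the homology of the cone. So the two cobordism maps agree for $D_{-p}$.

By part (1), $X\setminus B^4$ is the composite of $D_{-p}\setminus B^4$ with an integral homology cobordism from $L(p,1)$ to $L(p,1)\#Y$. The structures $\mathfrak t_\pm$ differ by the Poincaré dual of the zero section of $D_{-p}$, so they agree on this homology cobordism. The composition law now gives $\Phi_+=\Phi_-$ for $X$.

Thus $b_0+b_{-p}$ lies in the image of $\mathcal D_*$ for $K$. The only components of $\mathcal D$ that map to $B_0$ are $v_0$ and $h_p$. Taking the $B_0$ component therefore gives
$$1\in\big(U^{V_0(K)},\,U^{V_p(K)+p}\big).$$
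Since $p>0$, this forces $V_0(K)=0$.

### Part (3)

The signature statement is Proposition 3.1 with $r=-1$.

For the Arf invariant we use the argument of [LS, Corollary 1.15], which part (1) now makes available for every slope. The Casson–Walker surgery formula, applied to $S^3_{-p}(K)\cong S^3_{-p}(O)\#Y$, shows that the Casson invariant of $Y$ is
$$\lambda(Y)=-\frac1p\cdot\frac{\Delta_K''(1)}2 .$$
Since $Y$ bounds a contractible manifold, its Rokhlin invariant vanishes, so $\lambda(Y)$ is even. Hence $\Delta_K''(1)/2$ is even, which means that $\operatorname{Arf}(K)=0$. ∎

## 5. Proof of Theorem C

A convex torus is *mixed* if it lies between two basic slices whose union is virtually overtwisted. We use two known results.

**(C1)** [CEM, Theorem 1.11(1)]. Suppose that $C_{p,q}(J)$ has a Legendrian representative with $tb=pq+k$, where $k>0$. Then $J$ has a solid torus neighborhood whose boundary has a collar of the following form: it is a continued fraction block with $k$ positive and $k$ negative basic slices, and its central torus has dividing slope $q/p$.

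**(C2)** [CM, Theorem 1.1]. Let $W$ be an exact filling of a contact 3-manifold that contains a mixed torus $T$. Then there is a slope $e$ on $T$, at distance one from the dividing slope, with the following property. Cut the 3-manifold along $T$, and fill both new boundary components with tight solid tori of meridional slope $e$. The result has an exact filling $W'$, possibly disconnected. The filling $W$ is recovered from $W'$ by attaching a symplectic round 1-handle along the Legendrian cores of the two new solid tori.

Attaching such a round handle amounts to attaching a Weinstein 1-handle and then a Weinstein 2-handle along the sum of the two cores across the 1-handle [Av, CM].

Assume that $\overline{tb}(C_{p,q}(J))>pq$. Then $q=-1$ by [LS, Corollary 1.17]. The unknot is Lagrangian slice, so we may assume that $J$ is nontrivial.

**Step 1: a mixed torus.** Take the block given by (C1). The basic slices in a continued fraction block can be shuffled [Hn, §4.4.5]. We may therefore arrange that the two slices adjacent to the central torus $T$ have opposite signs. Then $T$ is mixed, has dividing slope $-1/p$, and bounds a tubular neighborhood $N$ of $J$.

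**Step 2: splitting the ball.** Apply (C2) to the standard filling $B^4$ of $S^3$. Write $e=x/y$ in the meridian–longitude coordinates of $J$. The distance condition is $|xp+y|=1$. Since $p\geq2$, it implies $y\ne0$.

The split manifold is $M_0\sqcup M_1$. Here $M_0$ is the filling of $N$ along $e$, and $M_1=S^3_{x/y}(J)$. The group $H_1(M_0)$ is finite, of order $|y|$. Let $\ell_i\subset M_i$ be the Legendrian core of the new solid torus.

The cocore of the round handle is a properly embedded solid torus in $B^4$. It separates, because $H_1(B^4)=0$. Hence $W'=W_0\sqcup W_1$ with $\partial W_i=M_i$. The Mayer–Vietoris sequence gives an isomorphism
$$\mathbb Z=H_1(S^1\times D^2)\longrightarrow H_1(W_0)\oplus H_1(W_1),$$
which sends a generator to $(\pm[\ell_0],\pm[\ell_1])$.

The class $[\ell_0]$ has finite order, since $H_1(M_0)$ is finite. So $[\ell_1]$ has infinite order in $H_1(W_1)$, and hence in $H_1(M_1)$. This forces $x=0$ and $|y|=1$. Therefore $M_0=S^3$, the knot $\ell_0$ is an unknot, and $\ell_1$ is the dual knot of $J$ in $M_1=S^3_0(J)$.

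**Step 3: the Lagrangian disk.** The filling $B^4$ is obtained from $W_0\natural W_1$ by attaching a Weinstein 2-handle along $\ell_0\#\ell_1$. The cocore of this handle is a Lagrangian disk with Legendrian boundary $J'\subset (S^3,\xi_{\rm std})$.

The exterior of $J'$ is the exterior of the attaching circle $\ell_0\#\ell_1$ in $M_0\#M_1$. Since $\ell_0$ is an unknot in $S^3$, this is the exterior of $\ell_1$ in $S^3_0(J)$, which is the exterior of $J$. These identifications preserve orientation. Knots are determined by their oriented complements [GL2], so $J'$ has the knot type of $J$. Thus $J$ is Lagrangian slice.

Finally, let $K$ be a non-hyperbolic knot with a reducible Legendrian surgery of slope $n$. By [Mo, Sc], we have $K=C_{p,q}(J)$ and $n=pq<\overline{tb}(K)$. By the above, $q=-1$ and $J$ is slice. Hence $K$ is concordant to $C_{p,-1}(O)=O$. ∎
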